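# Complete Twisted Cubics and Schubert's Characteristic Numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** A complete twisted cubic is a limit of triples of cycles, each formed by a twisted cubic, its tangent lines and its osculating planes. We prove that the boundary of the space of complete twisted cubics consists of exactly the eleven degenerations listed by Schubert in 1879, and we prove the linear relations on which his calculations rest. We then give a closed formula for the number of twisted cubics satisfying any general Schubert conditions on their points, tangent lines and osculating planes. We also show that the corresponding triple Hilbert scheme has more than the expected twelve boundary components.

## 1. Introduction

### 1.1. History and motivation

In [S], Schubert treats a twisted cubic as three curves at once: the curve $C$ of its points, the curve $\Gamma$ of its tangent lines, and the curve $C^*$ of its osculating planes. Asking one of them to meet a Schubert variety gives eight nontrivial conditions.

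| symbol | condition | codimension |
|---|---|---|
| $\nu$, $P$ | $C$ meets a given line; contains a given point | 1, 2 |
| $\rho$, $\rho'$ | a tangent lies in a given plane; contains a given point | 1, 1 |
| $Q$, $T$ | a tangent belongs to a given pencil; is a given line | 2, 3 |
| $\nu'$, $P'$ | an osculating plane contains a given line; is a given plane | 1, 2 |

There are 5374 monomials of total codimension 12 in these symbols, and each stands for a *characteristic number*. Schubert's method is to list eleven degenerations of the triple $(C,\Gamma,C^*)$ and to express the conditions of codimension one in terms of them. Hilbert's fifteenth problem asks for a justification of calculations of this kind. Here it raises two questions.

**Question 1.1.** Is Schubert's list of degenerations complete, and are his relations true?

**Question 1.2.** How many twisted cubics satisfy a given collection of these conditions?

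Alguneid [A] showed that the eleven degenerations exist. Piene described them as schemes [P1], and found a twelfth boundary divisor in the triple Hilbert scheme [P2]. Kleiman, Strømme and Xambó [KSX] verified numbers in $\nu$ and $\rho$, among them $\nu^{12}=80160$. Stable maps give all the numbers in $\nu,\rho,P$ (cf. [Pa], [Ko]). However, a stable map to $\mathbb P^3$ does not determine the limits of $\Gamma$ and $C^*$.

Cavazzani [C] approached both questions through G.I.T. quotients of the space of complete collineations, which contain three of the eleven divisors. He observed, without proving an enumerative statement, that a volume on these quotients equals Schubert's value $\nu^6\nu'^6=1146960$. He also suggested that the triple Hilbert scheme has only the twelve known boundary components.

We answer both questions, and we show that this last suggestion fails.

### 1.2. Summary

In Section 2 we define the space $\mathcal M$ of complete twisted cubics, and attach to a degenerating cubic three piecewise affine functions on a tree. This is close in spirit to limit linear series [EH] and to the study of germs of matrices in [AF]. A convexity property of these functions shows that almost all types of limit depend on at most ten parameters. In Section 3 we examine the remaining types.

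**Theorems 3.1 and 3.3.** *The boundary of $\mathcal M$ has exactly eleven irreducible components $\lambda,\kappa,\omega,\vartheta,\delta,\eta,\delta',\vartheta',\omega',\kappa',\lambda'$. Moreover*
$$\nu=\tfrac32\lambda+\tfrac32\kappa+\tfrac12\omega+\tfrac52\vartheta+2\delta+3\eta+3\delta'+\tfrac92\vartheta'+\tfrac32\omega'+\tfrac32\kappa'+\tfrac32\lambda',$$
$$\rho=\lambda+\kappa+\omega+3\vartheta+2\delta+2\eta+2\delta'+3\vartheta'+\omega'+2\kappa'+3\lambda',$$
*and dually for $\nu'$ and $\rho'$.*

These relations apply directly only to monomials that contain a divisor. In Section 4 we remove this restriction, by showing that $\Theta=8\nu-3\rho-3\rho'$ is invertible in localized equivariant cohomology.

**Theorem 4.3.** *Every characteristic number is obtained by evaluating the conditions on the localized class*
$$[\mathcal M]=\Theta^{-1}\big(3[\kappa]+3[\kappa']-2[\omega]+6[\omega']+2[\vartheta]+18[\vartheta']+4[\delta]+12[\delta']+12[\eta]\big),$$
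*in which each of the nine terms is an explicit expression in divided differences.*

In Section 5 we evaluate some of the numbers, including $\nu^6\nu'^6$, and construct a thirteenth boundary component of the triple Hilbert scheme. We have not compared the formula entry by entry with Schubert's printed tables, and we do not treat conditions on chords.

## 2. Complete twisted cubics

### 2.1. Definition and first properties

We work over $\mathbb C$. Let $V=\mathbb C^4$ with basis $e_1,\dots,e_4$, let $G=SL(V)$ and $H=PGL_2$, and let $\mathbb G_k$ be the Grassmannian of $k$-dimensional subspaces of $V$. Let $W$ be the space of binary cubics, written as polynomials in $t$.

An isomorphism $\phi:V^*\to W$ parametrizes a twisted cubic. Its Wronskians of order $k$ define maps $\phi_k:\mathbb P^1\to\mathbb G_k$ for $k=1,2,3$. The images are $C,\Gamma,C^*$, of degrees $3,4,3$.

The space $W$ has an $SL_2$-invariant symplectic form. If $E\subset W$ is a net, then $E^\perp$ is spanned by the Wronskian $\operatorname{Wr}(E)$. If $E$ is a pencil, then $E^\perp=\operatorname{Wr}(E,W)$, and $E$ and $E^\perp$ have proportional Wronskians.

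**Definition 2.1.** The space $\mathcal M$ of *complete twisted cubics* is the normalization of the closure of $\mathcal U=\{(C,\Gamma,C^*)\}\cong PGL_4/H$ in the product of the Chow varieties of $\mathbb G_1,\mathbb G_2,\mathbb G_3$.

Since $\mathcal U$ is affine, the boundary $\mathcal M\setminus\mathcal U$ has pure dimension 11. Projective duality acts on $\mathcal M$, exchanging $C$ and $C^*$. We denote it by a prime.

### 2.2. The tree of a degeneration

Let $\mathbb K$ be the field of Puiseux series in $q$, with valuation $v$ and valuation ring $\mathcal O$. Every point of $\mathcal M$ is the limit of an *arc*, that is, of an isomorphism $\phi$ defined over $\mathbb K$. Put $\Lambda=\phi(V^*\otimes\mathcal O)$.

Let $\mathscr T$ be the tree of discs $\xi=\{v(t-t_0)\ge r\}$, with $r\in\mathbb Q$. The coordinate $\tau=(t-t_0)/q^r$ defines a model of $\mathbb P^1$, whose special fibre $\mathbb P^1_\xi$ is the set of directions at $\xi$. Reducing $\phi_k$ gives maps $\phi_{k,\xi}:\mathbb P^1_\xi\to\mathbb G_k$.

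By semistable reduction, almost all these maps are constant, and the $k$-th limit cycle is $\sum_\xi(\phi_{k,\xi})_*[\mathbb P^1_\xi]$. The maps also fit together: if $\phi_{k,\xi}$ is constant for every $\xi$ inside a segment, then the maps at the two ends take the same value in the directions of the segment.

Choose a basis $f_1,\dots,f_4$ of $\mathcal O\langle1,\tau,\tau^2,\tau^3\rangle$ such that
$$\Lambda=\langle q^{n_1}f_1,\dots,q^{n_4}f_4\rangle,\qquad n_1\le\dots\le n_4 .$$
The *gaps* at $\xi$ are $g_k(\xi)=n_{k+1}-n_k$. When $g_k(\xi)>0$, the reductions $\bar f_1,\dots,\bar f_k$ span a well-defined subspace $E_k(\xi)\subset W$.

Given a direction $z\in\mathbb P^1_\xi$, we can adjust the basis so that the $\bar f_i$ have distinct orders $a_i$ at $z$, with $a_k<a_{k+1}$ whenever $g_k(\xi)=0$. We call the permutation $a_1a_2a_3a_4$ of $0123$ the *type* of $z$, and set
$$b_k=a_1+\dots+a_k-\binom k2 .$$

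**Lemma 2.2.**

1. *The function $g_k$ is piecewise affine on segments, with slope $a_{k+1}-a_k\neq0$ in the direction $z$.*
2. *The map $\phi_{k,\xi}$ is nonconstant if and only if $g_k(\xi)=0$.*
3. *The part of the $k$-th limit cycle coming from the points of $\mathscr T$ in the direction $z$ has degree $b_k$.*

*Proof.* Along a chain of discs, $n_1+\dots+n_k$ is the least valuation of the $k\times k$ minors of $\phi$, so it is a minimum of finitely many affine functions. Take $z=0$ and substitute $q^s\tau$ for $\tau$. For small $s>0$, this replaces $n_i$ by $n_i+sa_i$, which proves (1).

The Plücker coordinates of $\phi_k$ are $q^{n_I}\operatorname{Wr}(f_i:i\in I)$, where $|I|=k$ and $n_I=\sum_I n_i$. Those with $n_I$ minimal survive in the reduction, and they vanish at $z$ to order $\sum_Ia_i-\binom k2$. If $g_k>0$, only one survives. If $g_k=0$, two with different orders survive. This proves (2).

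The least of these orders is $b_k$. So a general complex combination of the Plücker coordinates has $b_k$ roots in the direction $z$, which proves (3). ∎

The proof also describes the maps at $\xi$.

- If $g_2>0$, then $\phi_{2,\xi}$ is a fixed line $L$. If moreover $g_1=0$, then $\phi_{1,\xi}$ maps to $L$ by the pencil $E_2$. If $g_3=0$, then $\phi_{3,\xi}$ maps to the planes through $L$ by $E_2^\perp$.
- If only $g_2$ vanishes, then $\phi_{2,\xi}$ maps to a pencil of lines by the linear system $\operatorname{Wr}(E_1,E_3)$.
- If $g_1=g_2=0<g_3$, we get the plane curve defined by the net $E_3$, with its tangents. Dually, $g_2=g_3=0<g_1$ gives a cone.
- If all gaps vanish, the limit lies in $\mathcal U$.

### 2.3. Limits made of lines

**Proposition 2.3.** *Consider the arcs for which no point of $\mathscr T$ satisfies any of the following:*

- *$g_1=g_2=0$;*
- *$g_2=g_3=0$;*
- *$g_1=g_3=0$, and $\operatorname{Wr}(E_2)$ has at least three distinct roots.*

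*Their limits lie in a closed subset of $\mathcal M$ of dimension at most* 10.

*Proof.* Let $A$ be the finite set of zeros of $g_2$. Each $\xi\in A$ maps to a pencil of lines with some degree $d_\xi$, and $\sum d_\xi=4$. Let $S$ be the subtree spanned by $A$. By Lemma 2.2, a direction at a point of $S$ belongs to $S$ exactly when $b_2>0$. We call the components of $S\setminus A$ *regions*.

**The pencils.** Fix $\xi\in A$, and let $f$ and $f^*$ span $E_1$ and $E_3^\perp$. In a direction $z$ they vanish to orders $m=b_1$ and $m^*=b_3$. Call $z$ *marked* if $(m,m^*)\ne(0,0)$, and call $\phi_{2,\xi}(z)$ a *marked line*. Up to duality, the marked directions are as follows.

| $(m,m^*)$ | $(1,0)$ | $(1,1)$ | $(2,0)$ | $(3,1)$ | $(2,2)$ | $(3,2)$ | $(3,3)$ |
|---|---|---|---|---|---|---|---|
| type | 1023 | 1032 | 2013 | 3012 | 2031 | 3021 | 3120 |
| $b_2$ | 0 | 0 | 1 | 2 | 1 | 2 | 3 |

A zero of $g_1$ or $g_3$ lies in a marked direction from a nearest point of $A$. Hence the limit is determined, up to finitely many choices of multiplicities, by the pencils and their marked lines.

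In each column, $m+m^*-1=b_2+\min(m,m^*,2)$. Since $\sum(m+m^*)=6$ and $\sum b_2=4-d_\xi$, the number of marked directions is
$$r=d_\xi+2-\sum_z\min(m,m^*,2).$$
Let $u_\xi\le1$ be the number of directions with $m,m^*\ge2$. We claim that the pencil and its marked lines depend on at most
$$6+d_\xi-u_\xi \tag{2.1}$$
parameters. If $f$ and $f^*$ have a common root, this follows from the trivial bound $5+r$.

Otherwise $r=d_\xi+2\ge4$. The relation $f\perp f^*$ is a nontrivial condition on the $r$ roots, because $W$ is irreducible. So the pair $(f,f^*)$ has at most $r-4$ moduli. The marked lines in a given pencil then depend on at most $r-1$ parameters, and (2.1) follows.

**The regions.** Let $R$ be a region with $k_R\ge2$ ends. On $R$, the map $\phi_2$ reduces to a fixed line $L$. Each end gives a flag $(p,L,\pi)$, where $p$ and $\pi$ are the vertex and plane of the adjacent pencil.

At a point of $R$, the function $g_1$ decreases in at most one direction of $S$. Indeed, such a direction has $a_1>a_2$ and $a_1+a_2\ge2$. It is therefore a multiple root of the cubic spanning $E_1$, and there is at most one such root.

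Thus $g_1$ has no local maximum inside a segment of $R$. In particular it has at most one zero $\xi_1$ in $R$. If $g_1$ increases on entering $R$ at some end, then it increases along every path from that end. In that case it has no zero in $R$, and it increases on entering at no other end. Dually, the same holds for $g_3$, whose zero, if it exists, we call $\xi_3$.

Call an end *blocking* if $g_1$ or $g_3$ increases on entering there. By the table, the blocking ends are those with $m\le1$ or $m^*\le1$, and exactly one of the two gaps increases at such an end. Let $\beta_R\le2$ be their number.

Let $k_i$ be the valence of $\xi_i$ in $S$, with $k_i=1$ if $\xi_i$ does not exist. The points $p$ take at most $k_1$ values, and the planes $\pi$ at most $k_3$. We claim that
$$k_1+k_3\le k_R+2-\beta_R .$$
At least $\beta_R$ of the two zeros are missing, so this is clear unless both exist, in which case $\beta_R=0$. If $\xi_1\ne\xi_3$, then $(k_1-2)+(k_3-2)\le k_R-2$, as in any tree. If $\xi_1=\xi_3$, then $k_1=k_3=2$ by hypothesis. So the flags at the ends of $R$ depend on at most
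$$4+k_1+k_3\le 6+k_R-\beta_R \tag{2.2}$$
parameters.

**The count.** The points of $A$ and the regions are the vertices of a tree whose edges are the ends. For each edge, we match two flags by a fibre product of $G$-varieties over the flag variety, which lowers the dimension by 6. Each end is counted exactly once in $\sum\beta_R+\sum u_\xi$. Adding (2.1) and (2.2), we get at most
$$6+\sum d_\xi+\Big(\sum k_R-\sum\beta_R-\sum u_\xi\Big)=10$$
parameters. There are finitely many combinatorial types, so the proposition follows. ∎

## 3. The eleven degenerations

### 3.1. The boundary

We write $(p,\pi)$ for the pencil of lines through $p$ in $\pi$, and $L^*$ for the pencil of planes through a line $L$. In the table, all pencils $(p,\pi)$ contain $L$. For $\omega$ and $\vartheta$, the line $L$ is the tangent to the conic at $p$.

| | $C$ | $\Gamma$ | $C^*$ |
|---|---|---|---|
| $\lambda$ | nodal plane cubic, with flex tangents $M_i$ | its tangents | $M_1^*+M_2^*+M_3^*$ |
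| $\kappa$ | plane cubic with cusp $p$, cuspidal tangent $L$, flex tangent $M$ | its tangents $+\,(p,\pi)$ | $2L^*+M^*$ |
| $\omega$ | conic $+\,M$, with $M\in(p,\pi)$ | tangents to the conic $+\,2(p,\pi)$ | $3L^*$ |
| $\vartheta$ | conic $+\,L$ | tangents to the conic $+\,(p,\pi_+)+(p,\pi_-)$ | $3L^*$ |
| $\delta$ | $2L+M$, with $M\in(p_0,\pi_0)$ | $2(p_0,\pi_0)+(p_1,\pi_1)+(p_2,\pi_2)$ | $3L^*$ |
| $\eta$ | $3L$ | $\sum_{i=1}^4(p_i,\pi_i)$ | $3L^*$ |

For $\eta$, the cross-ratios of the four points and of the four planes must have the form
$$\ell=\frac{h(2+h)^3}{(2h+1)^3},\qquad \ell^*=\frac{h^3(2+h)}{2h+1}. \tag{3.1}$$
This is the classical parametrization of the modular equation of degree three. The preimage of $(0,0)$ is $\{0,-2\}$, and the two branches there are smooth and transverse. So (3.1) is birational onto a curve of bidegree $(4,4)$.

Each row is an irreducible family of dimension 11. The last is self-dual, so together with the duals there are eleven families.

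**Theorem 3.1.** *The boundary of $\mathcal M$ has exactly eleven irreducible components. They map birationally onto the closures of these eleven families.*

*Proof.* Take an arc tending to a general point of a boundary component. By Proposition 2.3, after a change of the parameter $t$ over $\mathbb K$ we have
$$\Lambda=\tilde E+\epsilon\, W_{\mathcal O},\qquad v(\epsilon)>0,$$
where $\tilde E$ is a summand of $W_{\mathcal O}=W\otimes\mathcal O$, with reduction $E$. Up to duality, either $E$ is a net, or $E$ is a pencil whose Wronskian has at least three distinct roots.

Such an arc tends to the open orbit of a boundary divisor of the space $\Omega$ of complete collineations [DP]. Étale locally near that point, and up to regular changes of coordinates on $\mathbb P^1$ and $\mathbb P^3$, the universal cubic is
$$\Phi(t)=(f_1,\dots,f_k,\epsilon f_{k+1},\dots,\epsilon f_4).$$
Here $\epsilon$ is an equation of the divisor, and $\tilde E=\langle f_1,\dots,f_k\rangle$ varies in a slice transverse to the $H$-orbit of $E$. We now compute the limit in each case, writing $b=(b_1,b_2,b_3)$.

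**(a) $E$ is a net and $\operatorname{Wr}(E)$ has simple roots.** Then $E$ defines a nodal cubic. Each of the three flexes has $b=(0,0,1)$, and contributes the planes through its tangent. The limit is of type $\lambda$. Let $\tilde\lambda\subset\Omega$ be the corresponding open part of the divisor.

**(b) $E$ is a net and $\operatorname{Wr}(E)$ has a double root.** We can take
$$\Phi=(1,\ t^2,\ t^3+ct,\ \epsilon t).$$
There is a flex at $t=\infty$, and the cusp $t=0$ has $b=(0,1,2)$. For $v(t)>0$ we have $\Phi\to e_1$ and $\Phi''\to2e_2$. So the osculating planes tend to planes through $L=\langle e_1,e_2\rangle$.

Taking $v(t)=\min(v(c),v(\epsilon))$ in $\Phi'$, we find the pencil $(e_1,\pi)$. Here $\pi$ is the point $\lim[c:\epsilon]$ of $\mathbb P(V/L)$. So the limit is of type $\kappa$. If $v(c)<v(\epsilon)$, then $\pi$ is the plane of the cubic and the limit is not general. Otherwise the arc tends to the exceptional divisor $\tilde\kappa$ of the blow-up of $(c,\epsilon)$, in the chart where $c/\epsilon$ is regular.

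**(c) $E$ is a net and $\operatorname{Wr}(E)$ has a triple root.** We can take
$$\Phi=(t,\ t^2+c_2,\ t^3+c_3,\ \epsilon),\qquad \operatorname{Wr}(\tilde E)=2(t^3-3c_2t+c_3).$$
We get a conic, and $t=0$ has $b=(1,2,3)$. The residual line of $C$ joins $p=e_1$ to $\lim[0:c_2:c_3:\epsilon]$.

For $v(t)>0$ we have $\Phi'\to e_1$ and $\Phi''\to2e_2$. Hence $C^*=3L^*$, and the rest of $\Gamma$ consists of two pencils $(p,\pi_\pm)$ containing $L$. To find them, note that the tangent line contains
$$\Phi-t\Phi'=(0,\ c_2-t^2,\ c_3-2t^3,\ \epsilon).$$
Cutting with a general plane through $p$, we get $\pi_\pm=\lim[c_3-2t_\pm^3:\epsilon]$. Here $t_\pm$ are the roots of positive valuation of
$$c_2-t^2=\beta(c_3-2t^3)+\gamma\epsilon,$$
with $\beta,\gamma\in\mathbb C$ general. Put $r=\min(v(c_3),v(\epsilon))$. There are two cases.

- Suppose $3v(c_2)>2r$. Then $3v(t_\pm)>r$, so $\pi_+=\pi_-=\lim[c_3:\epsilon]$ and the limit is of type $\omega$. For a general limit, the residual line leaves the plane of the conic. The arc then tends to the exceptional divisor $\tilde\omega$ of the blow-up of $(c_2,c_3,\epsilon)$, in the chart where $c_2/\epsilon$ and $c_3/\epsilon$ are regular.

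- Suppose $3v(c_2)\le2r$. Then the residual line is $L$, the limit is of type $\vartheta$, and $t_\pm\sim\pm\sqrt{c_2}$. If $3v(c_2)<2v(\epsilon)$, one of the $\pi_\pm$ is the plane of the conic, and the limit is not general. Otherwise
$$\pi_\pm=\lim\,[c_3\mp2c_2^{3/2}:\epsilon].$$
The arc then tends to the exceptional divisor $\tilde\vartheta$ of the blow-up of $(c_2,c_3,\epsilon)$ with weights $(2,3,3)$. We use the smooth chart with coordinates $\epsilon/c_2$, $c_3/\epsilon$ and $c_2^3/\epsilon^2\neq0$. This blow-up is $H$-equivariant, because $c_3=0$ is the osculating plane to the curve of cubes at $t^3$.

**(d) $E$ is a pencil and $\operatorname{Wr}(E)$ has three distinct roots.** The double root has type $1203$ or $0312$, and by duality we assume the first. We can take
$$\Phi=(t+t^3,\ t^2+c,\ \epsilon t^3,\ \epsilon).$$
The pencils $E$ and $E^\perp=\langle t^3,1-3t^2\rangle$ give $2L$ and $3L^*$. They send $0,1,-1$ to three distinct points $p_i$ and three distinct planes $\pi_i$.

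The directions $\pm1$ have $b=(0,1,0)$ and give the two simple pencils. The direction $0$ has $b=(1,2,0)$. Since $\Phi'\to e_1$ there, it gives $2(p_0,\pi_0)$, together with the line joining $e_1$ to $\lim[0:c:0:\epsilon]$. The limit is of type $\delta$. For a general limit this line differs from $L$. The arc then tends to the exceptional divisor $\tilde\delta$ of the blow-up of $(c,\epsilon)$, in the chart where $c/\epsilon$ is regular.

**(e) $E$ is a pencil and $\operatorname{Wr}(E)$ has four distinct roots.** Each root has $b=(0,1,0)$. The points $p_i$ and the planes $\pi_i$ are the branch points of $E$ and of $E^\perp$. Normalize three ramification points and their images to be $0,1,\infty$. Then $E$ defines the map
$$t\mapsto\frac{t^2(2+h-t)}{(2h+1)t-h}.$$
Its fourth ramification point is $h(2+h)/(2h+1)$, with image $\ell$. The other pencil with the same Wronskian is $E^\perp$, and it has parameter $-(2+h)/(2h+1)$. This gives (3.1), so the limit is of type $\eta$. Let $\tilde\eta\subset\Omega$ be the corresponding open part of the divisor.

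With the duals, we have found eleven irreducible divisors $\tilde D$, each on a smooth partial compactification of $PGL_4$. In every case the limit cycle depends only on the point of $\tilde D$ to which the arc tends. By Zariski's main theorem, the map $PGL_4\to\mathcal U$ extends to a morphism $PGL_4\cup\tilde D\to\mathcal M$. We have shown that the general point of each boundary component lies in the image of some $\tilde D$.

Finally, the points of $\tilde D$ with a given general limit cycle form one free $H$-orbit. In (a)–(c), the parametrization of the plane curve is unique up to a unique element of $H$, and the remaining coordinates are read off from $\pi$, from $M$, or from $\{\pi_+,\pi_-\}$. In (d) and (e), an ordering of the simple pencils fixes the normalization of $t$. The points and planes then determine the remaining data; in (e) we use the birationality of (3.1). This proves that the components map birationally onto their images. ∎

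### 3.2. Schubert's relations

**Lemma 3.2.** *The pullback of each boundary component $D$ to $PGL_4\cup\tilde D$ is $\tilde D$, with multiplicity one.*

*Proof.* By duality we may assume that we are in one of the cases (a)–(e). Then $E$ has no double base point, so the image of $\tilde D$ in $\mathbb P\operatorname{Hom}(V^*,W)$ is $SL_2$-stable. Hence $H$ acts properly near $\tilde D$.

At a general point of $\tilde D$ the stabilizer is trivial, so a small analytic slice meets each orbit at most once. The slice maps injectively to $\mathcal U$ away from $\tilde D$, and its intersection with $\tilde D$ dominates $D$. So it is unramified over $\mathcal M$ at a general point of $\tilde D$. ∎

**Theorem 3.3.** *The relations stated in Section 1.2, and their duals, hold in the $G$-equivariant Chow group of $\mathcal M$ with rational coefficients.*

*Proof.* The Chow form of $C$ is $\operatorname{Res}(\phi u,\phi u')$, which has degree 6 in $\phi$. The equation of the planes containing a line of $\Gamma$ is $\operatorname{Disc}(\phi u)$, which has degree 4. These forms define morphisms from $\mathcal M$ to projective spaces, whose hyperplane classes are $\nu$ and $\rho$.

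Thus $(\det\phi)^3/\operatorname{Res}^2$ and $\det\phi/\operatorname{Disc}$ are $G$-invariant sections of $2\nu$ and $\rho$ over $\mathcal U$, with no zeros there. By Lemma 3.2, we can compute their orders along $D$ on an arc transverse to $\tilde D$. The valuation of each form is its least valuation on elements of $\Lambda$. In the table, $E$ and $f$ are general, and $W$ stands for $W_{\mathcal O}$.

| | $\Lambda$ | $v(\det)$ | $v(\operatorname{Res})$ | $v(\operatorname{Disc})$ |
|---|---|---|---|---|
| $\lambda$ | $E+qW$, $\dim E=3$ | 1 | 0 | 0 |
| $\kappa$ | $\langle1,t^2,t^3\rangle+qW$ | 1 | 0 | 0 |
| $\omega$ | $\langle t,t^2,t^3\rangle+qW$ | 1 | 1 | 0 |
| $\vartheta$ | $\langle t,t^2+q^2,t^3\rangle+q^3W$ | 3 | 2 | 0 |
| $\delta$ | $\langle t+t^3,t^2\rangle+qW$ | 2 | 1 | 0 |
| $\eta$ | $E+qW$, $\dim E=2$ | 2 | 0 | 0 |
| $\delta'$ | $\langle t^3,1-3t^2\rangle+qW$ | 2 | 0 | 0 |
| $\vartheta'$ | $\langle t^3-3q^2t\rangle+q^3W$ | 9 | 9 | 6 |
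| $\omega'$ | $\langle t^3\rangle+qW$ | 3 | 3 | 2 |
| $\kappa'$ | $\langle t^2\rangle+qW$ | 3 | 3 | 1 |
| $\lambda'$ | $\langle f\rangle+qW$ | 3 | 3 | 0 |

The coefficient of $D$ is $\frac32v(\det)-v(\operatorname{Res})$ in $\nu$, and $v(\det)-v(\operatorname{Disc})$ in $\rho$. ∎

**Remark 3.4.** The coefficients agree with Schubert's as quoted in [C, §6.5], except for the last two in $\rho$, which are both printed there as 1. That reading would force $\rho=\rho'$.

## 4. Intersection theory

### 4.1. Localized classes

We use torus localization, which was applied to twisted cubics in [ES]. For its form on singular varieties, see [B].

Let $x_1,\dots,x_4$ be the weights of $V^*$ for the diagonal torus of $G$, so that $\sum x_i=0$. Put $x_{ij}=x_i-x_j$ and $\alpha_i=x_i-x_{i+1}$. The invariant curves in the three Grassmannians are:

- $X_{ij}$, the points of the line $\langle e_i,e_j\rangle$;
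- $Y_{ij}$, the lines through $e_i$ in the coordinate plane not containing $e_j$;
- $Z_{ij}$, the planes through $\langle e_i,e_j\rangle$.

A fixed triple of cycles is therefore a monomial $\mathbf m$ in these symbols. By the localization theorem, the class of an invariant family $S$ of triples, pushed forward to the Chow varieties, can be written uniquely as
$$[S]=\sum_{\mathbf m} e_{\mathbf m}(S)\,\mathbf m,\qquad e_{\mathbf m}(S)\in\mathbb Q(x).$$

We give each condition $\gamma$ a value $\gamma(\mathbf m)$ by adding the following contributions over the factors of $\mathbf m$, with multiplicity. Here $\{i,j,k,l\}=\{1,2,3,4\}$.
$$\begin{array}{ll}
X_{ij}:&\nu=x_i+x_j,\quad P=x_i^2+x_ix_j+x_j^2,\\
Y_{ij}:&\rho=x_i,\quad\rho'=-x_j,\quad Q=-x_ix_j,\quad T=-x_i^2(x_i+x_j),\\
Z_{ij}:&\nu'=x_i+x_j,\quad P'=x_k^2+x_kx_l+x_l^2 .
\end{array}\tag{4.1}$$

**Lemma 4.1.** *The number of twisted cubics satisfying general conditions $\gamma_1,\dots,\gamma_n$ of total codimension* 12 *is $\sum_{\mathbf m}e_{\mathbf m}(\mathcal M)\prod_i\gamma_i(\mathbf m)$.*

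*Proof.* On an equivariant resolution of $\mathcal M$, take the fibre product of the $n$ relevant universal cycles. Its part over the boundary has dimension at most $11+n$, while the Schubert varieties have total codimension $12+n$. By Kleiman's transversality theorem [K1], general translates meet it only over $\mathcal U$, and transversally.

A general cubic satisfying one of the conditions does so at a single point. So the required number is the product of the classes obtained by integrating the Schubert classes along the universal cycles.

Lift the Schubert classes equivariantly: to $x_1^2,x_1^3$ on $\mathbb G_1$, to the Schur polynomials in $x_1,x_2$ on $\mathbb G_2$, and to $x_4^2,-x_4^3$ on $\mathbb G_3$. Their integrals over the invariant curves are the values (4.1). The universal cycles are constant on each fixed component of the resolution, so localization gives the formula. ∎

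Put $X=X_{12}$, $Y=Y_{14}$ and $Z=Z_{12}$. These are the three curves determined by the standard flag. The group $S_4$ permutes all indices, and we set
$$\partial_i f=\frac{f-s_if}{\alpha_i},\qquad
\partial_{\rm Fl}f=\sum_{w\in S_4}w\frac{f}{\prod_{i<j}x_{ij}},\qquad
\partial_{\rm Gr}f=\sum_{w\in S_4/S_2\times S_2}w\frac{f}{x_{13}x_{14}x_{23}x_{24}} .$$
An operator acts only on the symbol or bracket that follows it. We use three rules, all immediate from localization.

- Adding the members of two independent families multiplies their classes.
- Suppose a family is attached equivariantly to the standard flag. Letting the point, line or plane of the flag move, with the other two fixed, applies $\partial_1$, $\partial_2$ or $\partial_3$. Letting the whole flag move applies $\partial_{\rm Fl}$. For a family attached to the standard line, letting the line move applies $\partial_{\rm Gr}$.
- Passing to the divisor of an invariant rational section of a line bundle multiplies each $e_{\mathbf m}$ by the weight of the bundle at $\mathbf m$.

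Duality exchanges $X\leftrightarrow Z$, $\alpha_1\leftrightarrow\alpha_3$ and $\partial_1\leftrightarrow\partial_3$.

### 4.2. Conics and cuspidal cubics

We work in the plane $\langle e_1,e_2,e_3\rangle$, with $p=e_1$ and $L=\langle e_1,e_2\rangle$. Let $\mathsf K$ be the class of the closure of the family of conics tangent to $L$ at $p$, taken with their tangents. Let $\mathsf N$ be the analogous class for cubics with cusp $p$ and cuspidal tangent $L$, taken with their tangents and with the planes through their flex tangent. A finer space of complete cuspidal cubics is studied in [MX].

**Proposition 4.2.** *We have*
$$(\alpha_2-\alpha_1)\mathsf K=X\partial_1(Y^2\partial_2X)+\tfrac12X^2(\partial_1Y)^2-\tfrac12Y^2(\partial_2X)^2-Y\partial_2(X^2\partial_1Y)$$
*and $(2\alpha_2-\alpha_1)\mathsf N=\mathsf N_0-\mathsf N_\infty$, where*
$$\begin{aligned}
\mathsf N_0={}&XYZ\,\mathsf K+3X^2\partial_1(Y^3\,\partial_2X\,\partial_2Z)+2X^2Z\,\partial_1Y\,\partial_1(Y^2\partial_2X)\\
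&+\tfrac43X^3Z(\partial_1Y)^3+2X^3\,\partial_1Y\,\partial_1(Y^2\partial_2Z),\\[4pt]
\mathsf N_\infty={}&\tfrac16Y^3(\partial_2X)^2\big(9X\partial_2Z+Z\partial_2X-3\alpha_2\,\partial_2X\,\partial_2Z\big)\\
&+Y^2\big(X^2\,\partial_1Y\,\partial_2X\,\partial_2Z+\partial_2(X^2\partial_1Y)\,\partial_2(XZ)\big)\\
&+Y\partial_2\big(X^3\partial_1(Y^2\partial_2Z)\big)+\tfrac32Y\partial_2\big(X^3Z(\partial_1Y)^2\big).
\end{aligned}$$

*Proof.* Use affine coordinates $(s,y)$ for the point $ye_1+se_2+e_3$. Then $L$ is the line at infinity, and the other lines through $p$ are vertical. Our curves are the graphs $y=F(s)=\sum F_js^j$ of polynomials of degree $n=2$ or $3$.

The function $F_n$ is semi-invariant, and the class of its divisor is $(n-1)\alpha_2-\alpha_1$ times the class of the family. We compute this divisor on the normalization, first for $n=3$. We name a pencil of lines by its vertex.

**Poles, when the roots stay finite.** Take an arc with $v(F_3)<0$. The curve tends to three lines through $p$, one for each root of $F$. If the roots stay finite, write the curve as
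$$\epsilon y=\sigma^3+b\sigma+c,\qquad\sigma=s-a,\quad \epsilon=1/F_3 .$$
The flex tangent is $\epsilon y=b\sigma+c$. The line $y=u\sigma+w$ is tangent to the curve when
$$4(b-\epsilon u)^3+27(c-\epsilon w)^2=0 .$$
Put $r=\min(v(c),v(\epsilon))$. There are four cases.

1. The limit roots $r_1,r_2,r_3$ are distinct. Then $\Gamma=3p$, and the flex tangent is $s=r_0$, where
$$r_0(\varepsilon_2-\varepsilon_1^2/3)=\varepsilon_3-\varepsilon_1^3/27$$
and the $\varepsilon_i$ are the elementary symmetric functions of the roots. This is the divisor $\epsilon=0$.
2. There is a double root $r_1$ and a simple root $r_2$. Then $\Gamma$ is $2p$ plus a point of the double line, and $9r_0=8r_1+r_2$. Three parameters occur only on the blow-up of $(4b^3+27c^2,\epsilon)$.
3. There is a triple root and $3v(b)>2r$. Then $\Gamma=p+2p'$ with $p'$ on the triple line, and the flex tangent passes through $p'$. Three parameters occur only on the blow-up of $(b,c,\epsilon)$.
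4. There is a triple root and $3v(b)\le2r$. Then the flex tangent is the triple line, and $\Gamma$ is $p$ plus two points on it. One of these is $p$ unless $3v(b)=2v(\epsilon)$. So three parameters occur only on the blow-up of $(b,c,\epsilon)$ with weights $(2,3,3)$.

As in Theorem 3.1, we obtain four divisors, each birational onto its image. The orders of $\epsilon$ along them are $1,1,1,3$.

The last two give the last two terms of $\mathsf N_\infty$ directly. For the first two, let $f$ be homogeneous of degree $d$ in the $r_i$, and of degree $d_i$ in $r_i$. On the product of the pencils at $p$, the closure of $\{f=0\}$ has class $\sum d_i[r_i=\infty]-d\alpha_2$. In case 1 we have $d=3$ and degrees $(1,3,3,3)$, and we divide by $3!$. In case 2 we have $d=1$ and degrees $(1,1,1)$. This gives the first two terms.

**Poles, when a root tends to infinity.** We show that these limits depend on at most two parameters.

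A limit of conormal curves is a sum of conormal curves [K2]. Hence $\Gamma$ consists of three pencils, whose vertices are singular points of the cubic $C$. Dually, each line of $C$ contains two of the vertices, counted with multiplicity. The flex tangent does too, since it is a singular point of the dual cubic. One vertex is $p$, because in $\operatorname{Disc}(F-us-w)$ the term $-27F_3^2w^2$ dominates the only cubic term $4F_3u^3$.

Rescale the equation to $\epsilon y=\sum f_js^j$ with $\min v(f_j)=0$, so that $v(f_3)>0$. The flex tangent is
$$\epsilon y=\Big(f_1-\frac{f_2^2}{3f_3}\Big)s+f_0-\frac{f_2^3}{27f_3^2}.$$
It tends to $L$ whenever $2v(f_2)\le v(f_3)$.

- If $C=L+L_1+L_2$ with $L_i\neq L$, then the flex tangent is $L$ and $p$ is a double vertex. The third vertex is also $p$ unless $L_1=L_2$.
- If $C=2L+L_1$ with $L_1\ne L$, then $p$ is a double vertex and lies on the flex tangent. Either the flex tangent is $L$, or $2v(f_2)>v(f_3)$. In the latter case $-4f_3f_1^3$ dominates the discriminant, and $\Gamma=3p$.
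- If $C=3L$, then either the vertices are distinct and the flex tangent is $L$, or two vertices coincide and the flex tangent passes through them.

Each case has at most two parameters. So $\mathsf N_\infty$ is the class of the whole polar divisor.

**Zeros.** We exhibit five monomial valuations, each given by the orders of some coordinates; the other coordinates have order zero. In the last row we use the coordinates in $F=F_3(s-a)^3+bs+c$. The points $p_i$ lie on $L$, and $M$ is a line through $p_1$. The limits follow by substitution in the discriminant and in the flex tangent.

| orders | $C$ | $\Gamma$ | flex tangent |
|---|---|---|---|
| $F_3:1$ | conic $+\,L$ | dual conic $+\,p$ | $L$ |
| $(F_2,F_3):(2,3)$ | $2L+M$ | $3p_1$ | any line through $p_1$ |
| $(F_2,F_3):(1,2)$ | $2L+M$ | $2p_1+p_2$ | $L$ |
| $(F_0,F_2,F_3):(-1,1,2)$ | $3L$ | $p_1+p_2+p_3$ | $L$ |
| $(a,F_3):(-1,2)$ | $3L$ | $2p_1+p_2$ | any line through $p_1$ |

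All these divisors except the fourth are birational onto their images. In the fourth, the $p_i$ are the finite critical values of $F(s)/s$. Its degree is therefore the number of triple covers of $\mathbb P^1$ with four given simple branch points, which is 4. With the orders $1,3,2,2,2$ of $F_3$, we get the five terms of $\mathsf N_0$.

To see that there are no other zeros, we compare degrees for the ample class $\nu+\rho+\nu'$. The degree of a term is $3!$ times its constant term after the substitution $X=Z=e^{x_1+x_2}$, $Y=e^{x_1}$. The first term of $\mathsf N_0$ has degree $1+3\cdot2+3\cdot2+1=14$, by the characteristic numbers $1,2,2,1$ of conics through a flag. Altogether,
$$\deg\mathsf N_0=14+72+30+8+30=154,\qquad\deg\mathsf N_\infty=10+36+63+45=154 .$$
So the list of zeros is complete.

**Conics.** For $n=2$, write $\epsilon y=(s-a)^2+c$. The dual conic tends to $p$ plus the point $(a,\lim c/\epsilon)$. As before, the poles are the divisor $\epsilon=0$ and the blow-up of $(c,\epsilon)$, both simple; limits with an infinite root depend on at most one parameter. These give the two negative terms. Plane duality replaces $F_2$ by a constant multiple of $1/F_2$, so the zeros are the two dual families. ∎

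### 4.3. The formula

**Theorem 4.3.** *The classes of the degenerations are*
$$\begin{aligned}
[\kappa]&=\partial_{\rm Fl}\big(\mathsf N\,Z^2\,\partial_3Y\big),\\
[\omega]&=\partial_{\rm Fl}\big(\mathsf K\,Z^3\,\partial_3(Y^2\partial_2X)\big),\\
[\vartheta]&=\tfrac12\,\partial_{\rm Fl}\big(\mathsf K\,XZ^3(\partial_3Y)^2\big),\\
[\delta]&=\tfrac12\,\partial_{\rm Gr}\big(X^2Z^3(\partial_1\partial_3Y)^2\,\partial_1\partial_3(Y^2\partial_2X)\big),\\
[\eta]&=\tfrac13\,\partial_{\rm Gr}\big(X^3Z^3(\partial_1\partial_3Y)^3\,\partial_1\partial_3((\alpha_1+\alpha_3)Y)\big),
\end{aligned}$$
*and their duals. Define $c_{\mathbf m}\in\mathbb Q(x)$ by*
$$\sum c_{\mathbf m}\mathbf m=3[\kappa]+3[\kappa']-2[\omega]+6[\omega']+2[\vartheta]+18[\vartheta']+4[\delta]+12[\delta']+12[\eta].$$
*Then the number of twisted cubics satisfying general conditions $\gamma_1,\dots,\gamma_n$ of total codimension* 12 *is*
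$$\sum_{\mathbf m}\frac{c_{\mathbf m}\,\gamma_1(\mathbf m)\cdots\gamma_n(\mathbf m)}{8\nu(\mathbf m)-3\rho(\mathbf m)-3\rho'(\mathbf m)} .$$

*Proof.* The first four classes translate the table of Section 3.1 by the rules of Section 4.1. The factors $\frac12$ account for the ordering of two pencils.

For $\eta$, fix $L$ and order the four pencils. By (3.1), we get a hypersurface of degree 4 in each factor of $(\mathbb P^1\times\mathbb P^1)^4$. Its equation is invariant under $PGL_2\times PGL_2$, so its equivariant class is twice the first Chern class of the tangent bundle. Each of the four pencils thus contributes $2(\alpha_1+\alpha_3)$. Dividing by $4!$ gives the coefficient $\frac13$.

By Theorem 3.3, the coefficients of $\lambda$ and $\lambda'$ in $\Theta=8\nu-3\rho-3\rho'$ vanish, and the other nine are those in the statement. Hence
$$c_{\mathbf m}=\Theta(\mathbf m)\,e_{\mathbf m}(\mathcal M).$$
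By Lemma 4.1, it remains to show that $\Theta(\mathbf m)\ne0$ for every $\mathbf m$.

Write $\nu(\mathbf m)=\sum n_ix_i$, with $0\le n_i\le3$ and $\sum n_i=6$. If $\Theta(\mathbf m)=0$, then $\nu(\mathbf m)$ is divisible by 3 in the weight lattice, so the $n_i$ are congruent modulo 3. This forces $\nu(\mathbf m)=3(x_i+x_j)$, and therefore
$$(\rho+\rho')(\mathbf m)=8(x_i+x_j).$$
Set $x_i=x_j=1$, and set the other two weights equal to $-1$. The right side becomes 16. The left side is a sum of four roots by (4.1), so it is at most 8. This is a contradiction. ∎

## 5. Enumerative results and the Hilbert scheme

### 5.1. Lines and osculating planes

**Corollary 5.1.** *The numbers $N_b=\nu^{12-b}\nu'^b$ satisfy $N_b=N_{12-b}$, and are as follows.*

| $b$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|---|
| $N_b$ | 80160 | 201600 | 471960 | 806760 | 1060776 | 1146960 | 1146960 |

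*Proof.* Theorem 3.3 gives
$$\nu'-\nu=\omega-\omega'+2(\vartheta-\vartheta')+\delta-\delta' .$$
On the last four divisors, the pair $(C,C^*)$ depends on fewer than 11 parameters. Hence $N_{b+1}-N_b=w_b-w_{11-b}$, where $w_b=\nu^{11-b}\nu'^b\,\omega$.

Let the $x_i$ now denote the tautological classes of the flag of the conic at $p$. On $\omega$ we have $\nu'=3(x_1+x_2)$, so $w_b=0$ for $b\ge5$. The class $\nu$ is the sum of the incidence classes of the conic and of the line $M$. Integrating the second, third and fourth powers of the latter over the lines through $p$ gives $1$, $2x_1$ and $2x_1^2$. Therefore
$$w_b=3^b\Big[\tbinom{11-b}2I_{b,0}+2\tbinom{11-b}3I_{b,1}+2\tbinom{11-b}4I_{b,2}\Big].$$
Here $I_{b,j}$ is an integral over the $\mathbb P^3$-bundle of conics through a flag. With $h_k$ the complete symmetric polynomial, it equals
$$I_{b,j}=\partial_{\rm Fl}\Big(x_1^j(x_1+x_2)^b\,h_{6-b-j}(2x_1+2x_2,\ 2x_1+x_2+x_3,\ 2x_1+2x_3,\ x_1+2x_2+x_3)\Big).$$
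The values are:

| $b$ | 0 | 1 | 2 | 3 | 4 |
|---|---|---|---|---|---|
| $I_{b,0}$ | 0 | 184 | 184 | 104 | 24 |
| $I_{b,1}$ | 184 | 208 | 128 | 48 | 8 |
| $I_{b,2}$ | 92 | 76 | 36 | 8 | 0 |
| $w_b$ | 121440 | 270360 | 334800 | 254016 | 86184 |

Starting from $N_0=80160$ [KSX], we get the result. ∎

This proves Schubert's values for $\nu^6\nu'^6$ and $\nu^7\nu'^5$, discussed in [C, §6.4].

### 5.2. Numbers without a divisor

**Example 5.2.** Suppose four of the conditions are $P$, and lift them equivariantly to the four coordinate points. Then only fixed points at which $C$ spans $\mathbb P^3$ contribute. In Theorem 4.3 these occur only in $[\omega]$. Up to $S_4$, they are
$$\mathbf m_1=X_{12}X_{13}X_{14}Y_{13}^2Y_{14}^2Z_{12}^3,\qquad \mathbf m_2=X_{14}X_{12}X_{23}Y_{13}^2Y_{24}^2Z_{12}^3 .$$
For any product $f$ of conditions of total codimension 4, the formula becomes
$$P^4f=\frac12\sum_{w\in S_4}w\left(\frac{x_{12}^{-1}+x_{13}^{-1}+x_{14}^{-1}}{x_{12}\,x_{23}\,x_{24}}\,f(\mathbf m_1)-\frac{f(\mathbf m_2)}{x_{12}^2\,x_{14}\,x_{23}}\right).$$
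Evaluating at $x=(3,1,-1,-3)$, we find
$$P^6=1,\qquad P^5Q=P^5P'=6,\qquad P^4Q^2=32,\qquad P^4QP'=30,\qquad P^4P'^2=27 .$$

### 5.3. A thirteenth divisor

Let $MHilb$ be the closure of $\mathcal U$ in the product of the three Hilbert schemes. It has a boundary component over each of Schubert's degenerations. It also has Piene's twelfth component, on which $\Gamma$ is supported on two lines (cf. [P2], [C, §6.3]).

**Proposition 5.3.** *The boundary of $MHilb$ has at least thirteen irreducible components.*

*Proof.* In case (e), take $h^2+h+1=0$, so that $E=E^\perp$. Choose a Lagrangian complement $E'$, and take the arc with $\Lambda=E_{\mathcal O}+qE'_{\mathcal O}$. This arc is a one-parameter subgroup preserving the symplectic form up to scalars. So $\Gamma$ stays in the hyperplane $\Pi\subset\mathbb P^5$ defined by that form, and it spans $\Pi$.

The limit scheme of $\Gamma$ also spans $\Pi$. Indeed, $\Pi$ has affine coordinates $y_1,\dots,y_4$ of weights $1,1,1,2$, and the limit ideal consists of the parts of top weight of the equations of $\Gamma$. If this ideal contained a linear polynomial, it would contain one that is homogeneous for the weights. Since every polynomial of weight at most 1 is linear, $\Gamma$ itself would then satisfy a linear equation.

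The limit cycle has a 10-dimensional orbit. Its stabilizer contains the 4-dimensional unipotent radical of the stabilizer of $L$, and only a 3-dimensional subgroup of this radical preserves $\Pi$. So the limit triple of schemes has an orbit of dimension 11, whose closure is a boundary component.

This component is none of Schubert's, since its cycles depend on only ten parameters. It is not Piene's, since $\Gamma$ is supported on four lines. ∎
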